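\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.4cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\newcommand{\C}{\mathbf{C}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\PR}{\mathbf{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\tG}{\widetilde{G}}
\newcommand{\grd}[2]{\mathfrak{g}^{#1}_{#2}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\OG}{OG}

\title[Rationality of strata of differentials in low genus]{Rationality of the strata of abelian differentials on curves of genus at most eight}
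\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A partition $\mu$ of $2g-2$ determines a stratum $\cP(\mu)\subseteq \M_{g,n}$, which parametrizes curves with a canonical divisor of type $\mu$. We prove that every connected component of every stratum is rational for $g\leq 8$, and that the same holds in genus $10$ for the components dominating $\M_{10}$. When the zeros are left unlabelled, these components are stably rational.
\end{abstract}

\maketitle

\section{Introduction}

We work over the complex numbers. Let $g\geq 2$, and let $\mu=(m_1,\ldots,m_n)$ be a sequence of positive integers with sum $2g-2$. The (projectivized) \emph{stratum of abelian differentials} of type $\mu$ is
\[\cP(\mu)=\{(C,p_1,\ldots,p_n)\in\M_{g,n}:\ \OO_C(m_1p_1+\cdots+m_np_n)\cong K_C\}.\]
Its connected components are irreducible of dimension $2g-2+n$. The group $\Gamma\subseteq S_n$ of permutations preserving $\mu$ acts on $\cP(\mu)$, and the quotient is the stratum with \emph{unlabelled} zeros.

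The components were classified by Kontsevich and Zorich \cite{KZ}. The strata $\cP(2g-2)$ and $\cP(g-1,g-1)$ each have one \emph{hyperelliptic} component. Apart from these, a stratum of genus $g\geq 4$ has one component if some $m_i$ is odd. If every $m_i$ is even it has two, called \emph{odd} and \emph{even} according to the parity of $h^0(\sum \frac{m_i}{2}p_i)$.

Recall that a variety $V$ is \emph{stably rational} if $V\times\PR^m$ is rational for some $m$. Our result on the birational type of the strata is the following.

\begin{thm}\label{main}
Let $\cP$ be a connected component of $\cP(\mu)$. Suppose that $g\leq 8$, or that $g=10$ and $\cP$ dominates $\M_{10}$. Then $\cP$ is rational, and its image in $\cP(\mu)/\Gamma$ is stably rational.
\end{thm}

By \cite{Gen}, the components dominating $\M_{10}$ are those with $n\geq 9$, other than the even component of $\cP(2,\ldots,2)$. The proof of the theorem occupies Section \ref{proof}. First we review what was known and where the method comes from.

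The strata of genus $3$ were described explicitly by Looijenga and Mondello \cite{LM}. Barros \cite{Bar} took up the birational classification of strata in small genus. He proved uniruledness in a range of cases using pencils on K3 surfaces, and unirationality for $3\leq g\leq 6$ and $n\leq g-1$. Bud \cite{Bud} showed that the general curve in a non-hyperelliptic component has maximal gonality, and deduced uniruledness in genus $9$.

Some bound on the genus is necessary. The odd component of $\cP(2,\ldots,2)/\Gamma$ is birational to the moduli space of odd spin curves, which Farkas and Verra \cite{FV} showed to be unirational for $g\leq 8$ and of general type for $g\geq 12$. Further strata of general type are found in \cite{CCM}.

It is classical that a general hyperplane section of a canonical curve is a self-associated set of points. Such a set is encoded by a maximal isotropic subspace of a quadratic space, and the moduli space of ordered self-associated sets is rational \cite{DO,EP}. The work closest to ours is that of R\'ios Ortiz \cite{RO1,RO2}, who reconstructs general curves of genus $8$ and $10$ from self-associated sets and proves that $\M_g$ is stably rational for $g\leq 10$. In genus $10$ he shows that a general curve is determined by a general hyperplane section; together with \cite{DO}, his results give Theorem \ref{main} for $\mu=(1^{18})$.

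We use the same encoding for the non-reduced hyperplane section $\sum m_ip_i$. Following Pinkham \cite{Pin} and Wahl \cite{Wah}, we regard the curve as a deformation of negative weight of the cone over this section. A dimension count then presents the stratum as the quotient of a tower of affine bundles over an orthogonal Grassmannian. The group that acts is triangular, so a lemma of Miyata \cite{Miy} gives rationality without any analysis of stabilizers. The numerical input for the dimension count comes from Mukai's models of canonical curves \cite{Muk1,Muk2}, and in genus $10$ from \cite{CHM,Wah}.

\section{Proof of Theorem \ref{main}}\label{proof}

A point of a hyperelliptic component is a curve $y^2=f(x)$ marked at infinity, where $f$ has degree $2g+1$ or $2g+2$. We may take $f$ monic with roots summing to zero, and it is then unique up to rescaling the roots. Hence these components, labelled or not, are birational to weighted projective spaces.

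A canonical divisor on a hyperelliptic curve is invariant under the involution. If it contains $j$ pairs of conjugate points, the marked curve depends on $2g-1+j$ parameters, which is less than $2g-2+n$ except in the two cases just treated. So from now on we assume that $g\geq 3$ and that the general curve in $\cP$ is not hyperelliptic.

Let $(C,p_1,\ldots,p_n)\in\cP$ be non-hyperelliptic, and let $\omega$ be a differential with divisor $Z=\sum m_ip_i$. The canonical ring $R=\bigoplus_k H^0(K_C^k)$ is generated in degree one, so
\[A=R/\omega R=S/I,\qquad\text{where}\quad S=\Sym\bigl(H^0(K_C)/\C\omega\bigr).\]
We set
\[h(C,Z)=\sum_{k\geq 1}\dim\Hom_S(I,A)_{-k},\qquad b(g)=5g-4-\binom{g-1}{2}.\]
The values of $b(g)$ that we need are these:
\begin{center}
\begin{tabular}{|c||c|c|c|c|c|c|c|}
\hline
$g$ & $3$ & $4$ & $5$ & $6$ & $7$ & $8$ & $10$\\ \hline
$b(g)$ & $10$ & $13$ & $15$ & $16$ & $16$ & $15$ & $10$\\ \hline
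\end{tabular}
\end{center}
The restriction on the genus enters only through the following bound.

\begin{prop}\label{bound}
If $\cP$ is a non-hyperelliptic component as in Theorem \ref{main}, then $h(C,Z)\leq b(g)$ at a general point of $\cP$.
\end{prop}

We deduce the theorem from this in Sections \ref{rat} and \ref{stab}, and prove the bound in Sections \ref{normal} and \ref{BN}.

We allow a variety $Y$ acted on by a group $H$ to be reducible, provided that $H$ permutes its components transitively. We write $Y/H$ for a variety with function field $\C(Y)^H$. An \emph{affine bundle} over $Y$ means an $H$-equivariant torsor under an $H$-linearized vector bundle. A \emph{tower} over $Y$ is obtained by repeatedly passing to affine bundles and to invariant dense open subsets.

\subsection{Rationality in the labelled case}\label{rat}

Consider the algebra
\[E=\prod_{i=1}^n E_i,\qquad E_i=\C[t_i]/(t_i^{m_i}),\]
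and let $\tau\colon E\to\C$ be the sum over $i$ of the coefficient of $t_i^{m_i-1}$. The symmetric form $\tau(ee')$ on $E$ is non-degenerate. The variety $\OG(E)$ of its Lagrangian (that is, maximal isotropic) subspaces has two components, each of dimension $\binom{g-1}{2}$.

Let $G$ be the group of isometries of $E$ of the form $e\mapsto u\varphi(e)$, where $u$ is a unit and $\varphi$ is a product of automorphisms of the algebras $E_i$. A unit of $E$ has exactly $2^n$ square roots, so each $\varphi$ occurs with exactly $2^n$ units $u$. Thus $\dim G=2g-2-n$. Let $\tG$ be the group of linear automorphisms of $E\oplus\C w$ that preserve the line $\C w$ and induce an element of $G$ on the quotient $E$. Since $G$ preserves all the ideals $t_i^jE_i$, both $G$ and $\tG$ are groups of triangular matrices.

Now let $C$, $Z$, $\omega$ be as above. A \emph{trivialization} $\iota$ consists of an isomorphism $Z\cong\Spec E$ respecting the labels, together with a trivialization of $K_C|_Z$. It identifies each $H^0(K_C^k|_Z)$ with $E$. The functional
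\[H^0(K_C^2|_Z)\to\C,\qquad q\mapsto\sum_i\Res_{p_i}(q/\omega),\]
then becomes $e\mapsto\tau(ve)$ for a unit $v\in E$. We call $\iota$ \emph{adapted} if $v\in\C^*$. Trivializations with $v=1$ exist, again because units have square roots, and they form a torsor under $G$.

If $\iota$ is adapted, the image $\Lambda\subset E$ of $H^0(K_C)$ has dimension $g-1$ and is isotropic by the residue theorem. So $\Lambda\in\OG(E)$. Each graded piece of $A$ injects into the corresponding $H^0(K_C^k|_Z)$, so $A$ is the subalgebra of $E[z]$ generated by $\Lambda z$. In particular $S=\Sym\Lambda$ and its ideal $I$ depend only on $\Lambda$.

A \emph{frame} is a linear map
\[\phi=(\iota,\lambda w)\colon H^0(K_C)\to E\oplus\C w,\]
taken up to scalars, in which $\iota$ is adapted and $\lambda$ is a linear form with $\lambda(\omega)\neq 0$. The frames of a given marked curve form a single $\tG$-orbit, of dimension $\dim G+g$. A frame identifies $H^0(K_C)$ with $\Lambda\oplus\C w$, and so identifies the canonical ideal of $C$ with an ideal $J\subset S[w]$ reducing to $I$ modulo $w$. Conversely, the pair $(\Lambda,J)$ determines the marked curve and the frame up to isomorphism.

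Let $X$ be the set of pairs $(\Lambda,J)$ arising from the points of a small dense open subset of $\cP$. It is a constructible subset of a graded Hilbert scheme \cite{HS} over $\OG(E)$. The fibres of $X\to\cP$ are the $\tG$-orbits, so
\begin{equation}\label{dimX}
\begin{gathered}
\cP\text{ is birational to }X/\tG,\\
\dim X=(2g-2+n)+(2g-2-n)+g=5g-4.
\end{gathered}
\end{equation}
All the Hilbert schemes that we use embed equivariantly in products of Grassmannians of the representations $\Sym^d(E\oplus\C w)$. In particular they carry linearized ample line bundles.

\begin{prop}\label{tower}
There is a $G$-orbit of components of $\OG(E)$, with union $O$, such that $X$ is $\tG$-equivariantly birational to a tower over $O$. This tower depends only on $O$.
\end{prop}

\begin{proof}
An \emph{extension of order $k$} of $\Lambda$ is a homogeneous ideal of $S[w]$ containing $w^{k+1}$, whose quotient ring is flat over $\C[w]/(w^{k+1})$ and reduces to $A$ modulo $w$. If $(\Lambda,J)\in X$, then $J+(w^{k+1})$ is such an extension, because $\omega$ is not a zero divisor in $R$. By the graded form of \cite[Theorem 6.2]{Har}, the extensions of order $k$ lifting a given extension of order $k-1$ form a torsor under $\Hom_S(I,A)_{-k}$, if there are any.

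Let $X'$ be an irreducible component of $X$ of dimension $5g-4$. Let $X_k$ be the closure of its image under $(\Lambda,J)\mapsto(\Lambda,J+(w^{k+1}))$. We regard $X_0$ as a subvariety of $\OG(E)$. A canonical ideal is generated in degrees at most $4$, so $X'\to X_4$ is injective and hence birational.

Let $h_k$ be the dimension of $\Hom_S(I,A)_{-k}$ at a general point of $X_0$. Over a dense open subset of $X_{k-1}$, these spaces form a vector bundle compatible with base change, and liftings to order $k$ exist. After shrinking this subset, the scheme $Y_k$ of all liftings is therefore a torsor under a vector bundle of rank $h_k$. It contains a dense open subset of $X_k$. Proposition \ref{bound} now gives
\[5g-4=\dim X_4\leq\dim X_0+\sum_k h_k\leq\binom{g-1}{2}+b(g)=5g-4.\]
So equality holds throughout. This means that $X_0$ is a component of $\OG(E)$ and that each $X_k$ is the closure of $Y_k$. By induction on $k$, the varieties $X_k$, and hence $X'$, are determined by $X_0$.

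The formation of $Y_k$ and its torsor structure commute with the action of $\tG$, so the open subsets may be taken invariant. Finally, $X'$ dominates $\cP$ for dimension reasons, so its $\tG$-translates contain all the frames of a general point of $\cP$. We take $O=G\cdot X_0$.
\end{proof}

The variety $O$ is itself a tower over something simpler. Let $2s$ be the number of odd $m_i$, and put
\[L=\prod_i t_i^{\lceil m_i/2\rceil}E_i,\qquad E_0=L^\perp/L.\]
The subspace $L$ is isotropic and $G$-invariant. The space $E_0$ has the orthonormal basis $t_i^{(m_i-1)/2}$, with $m_i$ odd, and $G$ acts on it through the full group $\{\pm1\}^{2s}$ of sign changes.

\begin{lem}\label{base}
The variety $O$ is equivariantly birational to a tower over a variety $O_0$. If $s>0$ then $O_0=\OG(E_0)$, and if $s=0$ then $O_0$ is a point or $\PR(L)$.
\end{lem}

\begin{proof}
Suppose that $s>0$. Then $G$ contains an element of determinant $-1$, so $O=\OG(E)$. Since $\dim L<g-1$, a general $\Lambda$ in either component meets $L$ trivially. The subspace $\Lambda'=\Lambda\cap L^\perp$ then maps isomorphically onto a Lagrangian $\Lambda_0\subset E_0$. Given $\Lambda_0$, the possible $\Lambda'$ form a torsor under $\Hom(\Lambda_0,L)$. Given $\Lambda'$, the possible $\Lambda$ correspond to the Lagrangians of $\Lambda'^\perp/\Lambda'$ transverse to $L$, which form a torsor under $\bigwedge^2L$.

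If $s=0$, then $L$ is Lagrangian, and $G$ preserves both components of $\OG(E)$. In one of them the general $\Lambda$ is transverse to $L$, and such $\Lambda$ form a torsor under $\bigwedge^2L$. In the other the general $\Lambda$ meets $L$ in a line $\ell$, and for fixed $\ell$ such $\Lambda$ form a torsor under $\bigwedge^2(L/\ell)$.
\end{proof}

To pass to quotients we use a variant of the no-name lemma which does not require the action to be free.

\begin{lem}\label{miyata}
Let $H$ be an algebraic group of triangular matrices, and let $B$ be an $H$-variety with a linearized ample line bundle. If $Y$ is a tower over $B$, then $\C(Y)^H$ is purely transcendental over $\C(B)^H$.
\end{lem}

\begin{proof}
Ample line bundles stay ample on affine bundles and open subsets, so it suffices to treat a torsor $Y$ under a single vector bundle $\mathcal V$. Passing to the stabilizer of a component, we may assume that $B$ is irreducible.

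After twisting by a power of the ample bundle, $\mathcal V$ has non-zero sections. They form a rational representation of $H$. This has an eigenvector, because $H$ has a normal unipotent subgroup with diagonalizable quotient. Thus $\mathcal V$ has an invariant line subbundle over an invariant dense open subset. Dividing $Y$ by it and using induction on the rank, we reduce to rank one.

Then $\C(Y)=F(y)$ with $F=\C(B)$, and every element of $H$ preserves $F$ and sends $y$ to $ay+b$ for some $a,b\in F$. Miyata's lemma (\cite{Miy}; see also \cite[Theorem 3.1]{AHK}) states that, for any group acting in this way, $F(y)^H$ is either $F^H$ or a simple transcendental extension of $F^H$.
\end{proof}

By \eqref{dimX}, Proposition \ref{tower} and the two lemmas, $\C(\cP)$ is purely transcendental over $\C(O_0)^G$. It remains to see that $O_0/G$ is rational. If $O_0=\PR(L)$, the complement of an invariant hyperplane is an affine bundle over a point, and Lemma \ref{miyata} applies.

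If $s>0$, then $O_0/G=\OG(E_0)/\{\pm1\}^{2s}$ is the moduli space of ordered self-associated sets. We recall why it is rational \cite{DO,EP}. Split $E_0$ into two coordinate subspaces of dimension $s$. A general Lagrangian is the graph of an anti-isometry between them, so the quotient is birational to
\[\{\pm1\}^s\backslash \mathrm{O}(s)/\{\pm1\}^s.\]
By the Gram--Schmidt process, $\mathrm{O}(s)/\{\pm1\}^s$ is an open subset of the variety of complete flags in $\C^s$. The other copy of $\{\pm1\}^s$ acts linearly and diagonally on the big cell, and so has rational quotient by Lemma \ref{miyata}. Hence $\cP$ is rational.

\subsection{Stable rationality in the unlabelled case}\label{stab}

The group $\Gamma$ acts on $E$ by permuting the factors. Put $G_\Gamma=G\rtimes\Gamma$, and let it act on $E\oplus\C w$ by preserving $E$ and fixing $w$. It preserves $O$: this is clear if $s>0$, and if $s=0$ it holds because $\Gamma$ preserves $L$. The towers of Proposition \ref{tower} and Lemma \ref{base} are therefore $G_\Gamma$-equivariant, and in particular $\Gamma$ preserves $\cP$.

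A general curve in $\cP$ has no non-trivial automorphism $\sigma$ preserving $Z$. Indeed, such a $\sigma$ would persist over an open subset of the stratum, with $\sigma^*\omega=c\,\omega$ for a fixed root of unity $c$. By the existence of period coordinates, the classes of these differentials fill an open subset of $H^1(C,\C)$. So $\sigma$ acts on $H^1(C,\Z)$ as $\pm1$, and it is trivial because $C$ is not hyperelliptic.

Given a representative $\phi$ of a frame, normalize $\omega$ by $\lambda(\omega)=1$. Replacing $\phi$ by $a\phi$ then divides the constant $v$ by $a$, so every frame has a unique representative with $v=1$. It follows that $G_\Gamma$ acts generically freely on $X$, and that $X/G_\Gamma$ parametrizes a point of $\cP/\Gamma$ together with a linear form $\lambda$ on $H^0(K_C)$ not vanishing on $\omega$. Thus $X/G_\Gamma$ is birational to $(\cP/\Gamma)\times\PR^g$.

For an $H$-variety $Y$, let $\langle Y,H\rangle$ be the stable birational class of $(Y\times W)/H$, where $W$ is a generically free representation of $H$. A generically free action is generically a torsor, so equivariant bundles descend to the quotient. This is the usual no-name lemma \cite[\S3]{CTS}, and it has the following consequences.
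\begin{itemize}
\item The class $\langle Y,H\rangle$ is independent of $W$. It is the class of $Y/H$ when $H$ acts generically freely on $Y$.
\item The class is unchanged if $Y$ is replaced by a tower over $Y$, or by the product of $Y$ with a projective space or flag variety of a representation.
\end{itemize}
Also $\langle H\times^{H'}Y',H\rangle=\langle Y',H'\rangle$ for a closed subgroup $H'\subseteq H$. The class of $\cP/\Gamma$ is thus $\langle X,G_\Gamma\rangle=\langle O_0,G_\Gamma\rangle$.

Let $G_\Gamma$ act on the nilradical $\mathfrak n$ of $E$ through the algebra automorphisms $\varphi$. The orbit of $(t_1,\ldots,t_n)$ is open, with stabilizer $N=\{\pm1\}^n\rtimes\Gamma$. Therefore
\[\langle O_0,G_\Gamma\rangle=\langle O_0\times\mathfrak n,G_\Gamma\rangle=\langle O_0,N\rangle.\]
The group $N$ is a product of groups of signed permutations, one for each value taken by the $m_i$, and $\C^n/N$ is an affine space. This settles the case $s=0$.

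If $s>0$, the factors of $N$ belonging to even $m_i$ act trivially on $O_0$, and can be discarded for the same reason. The product $N'$ of the remaining factors lies in a group $H=\prod_j\mathrm{O}(a_j)\subseteq\mathrm{O}(E_0)$, where the $a_j$ are the multiplicities of the odd parts of $\mu$. As in \cite{RO2}, diagonalizing general symmetric matrices shows that $\bigoplus_j\Sym^2\C^{a_j}$ is birational to $H\times^{N'}\C^{2s}$. On the other hand, $H/\{\pm1\}^{2s}$ is open in the product of the flag varieties of the $\C^{a_j}$. Hence
\[\langle O_0,N'\rangle=\langle O_0,H\rangle=\langle O_0,\{\pm1\}^{2s}\rangle.\]
The last class is trivial, by Lemma \ref{miyata} and the rationality of $O_0/\{\pm1\}^{2s}$. So $\cP/\Gamma$ is stably rational.

\subsection{The bound on deformations of negative weight}\label{normal}

We turn to Proposition \ref{bound}. We use the following descriptions of canonical curves, of which the first is classical.

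\begin{prop}[\cite{Muk1,Muk2}]\label{mukai}
Let $C\subset\PR^{g-1}$ be a smooth non-hyperelliptic canonical curve.
\begin{enumerate}
\item If $g=3$ or $4$, or if $g=5$ and $C$ has no $\grd{1}{3}$, then $C$ is a complete intersection of type $(4)$, $(2,3)$ or $(2,2,2)$ respectively.
\item If $g=6$, and $C$ has no $\grd{1}{3}$ or $\grd{2}{5}$ and is not bielliptic, then $C$ is cut out on $\Gr(2,5)\subset\PR^9$ by four hyperplanes and a quadric.
\item If $g=7$ and $C$ has no $\grd{1}{4}$, then $C$ is a transverse linear section of the spinor tenfold in $\PR^{15}$.
\item If $g=8$ and $C$ has no $\grd{2}{7}$, then $C$ is a transverse linear section of $\Gr(2,6)\subset\PR^{14}$.
\end{enumerate}
\end{prop}

We will check in Section \ref{BN} that for $g\leq 8$ the general curve in $\cP$ satisfies these hypotheses. Here we prove that $h(C,Z)\leq b(g)$ for every canonical divisor $Z$ on such a curve, and on a general curve of genus $10$.

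In case (1), $\Hom_S(I,A)$ embeds in $\bigoplus_jA(d_j)$, where the $d_j$ are the degrees of the equations. The Hilbert function of $A$ begins $1,\ g-1,\ 2g-3,\ 2g-2$. So for $g=3,4,5$ the number $h(C,Z)$ is at most
\[1+2+3+4=10,\qquad (1+3)+(1+3+5)=13,\qquad 3(1+4)=15,\]
as required. For the other cases we need a lemma.

\begin{lem}\label{MCM}
Let $Y\subset\PR^m$ be a smooth arithmetically Gorenstein variety of dimension $d\geq1$, with ideal $J_Y$, coordinate ring $R_Y$ and normal bundle $\mathcal N$. Suppose that for all $k\in\Z$:
\begin{enumerate}
\item[(a)] $H^i(\mathcal N^\vee(k))=0$ for $0<i<d$;
\item[(b)] the map $(J_Y)_k\to H^0(\mathcal N^\vee(k))$ is surjective.
\end{enumerate}
If $A$ is the quotient of $R_Y$ by a homogeneous regular sequence of length $d$, then
\[\Hom(J_Y,A)\cong\Bigl(\bigoplus_kH^0(\mathcal N(k))\Bigr)\otimes_{R_Y}A.\]
\end{lem}

\begin{proof}
By (a), the module $M=\bigoplus_kH^0(\mathcal N^\vee(k))$ is maximal Cohen--Macaulay. By (b), it is the quotient of $J_Y/J_Y^2$ by a submodule of finite length. As $A$ has depth one, $\Hom(J_Y,A)=\Hom_{R_Y}(M,A)$. Since $R_Y$ is Gorenstein, $\Ext^i(M,R_Y)=0$ for $i>0$. Applying $\Hom(M,-)$ to the Koszul resolution of $A$ therefore gives $\Hom(M,A)=\Hom(M,R_Y)\otimes A$. Finally, $\Hom(M,R_Y)=\bigoplus_kH^0(\mathcal N(k))$, because $R_Y$ has depth at least two.
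\end{proof}

The three homogeneous varieties in Proposition \ref{mukai} are arithmetically Gorenstein and cut out by quadrics. We check (a) and (b) for them with Bott's theorem.

On $\Gr(2,5)$ and $\Gr(2,6)$ we have $\mathcal N=\bigwedge^2\mathcal Q\,(1)$, where $\mathcal Q$ is the tautological quotient bundle. The $\rho$-shifted weights of $\bigwedge^2\mathcal Q\,(k)$ are
\[(k+4,k+3\mid 2,0,-1)\qquad\text{and}\qquad(k+5,k+4\mid 3,2,0,-1).\]
If no entry is repeated, the first two entries lie both above or both below all the others. So $\mathcal N(k)$ has no intermediate cohomology, and (a) follows by Serre duality.

On the spinor tenfold we have $\mathcal N=\mathcal U(2)$, where $\mathcal U$ is the tautological bundle of rank $5$. The shifted weight of $\mathcal U^\vee(k)$ is $(5,3,2,1,0)+\frac k2(1,1,1,1,1)$. The sums of two of its entries take exactly the values $k+1,\ldots,k+8$. Either one of these vanishes or all have the same sign, which gives (a).

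In all three cases $\mathcal N^\vee$ is an irreducible homogeneous bundle. The space $H^0(\mathcal N^\vee(k))$ is zero for $k\leq1$. For $k\geq2$ it is an irreducible representation in which $(J_Y)_k$ has non-zero image. This gives (b). Bott's theorem also gives $H^0(\mathcal N(k))=0$ for $k\leq-2$, and
\[h^0(\mathcal N(-1))=10,\ 16,\ 15\qquad\text{for }g=6,\ 7,\ 8.\]

For $g=7$ and $g=8$ the ideal $I$ is the image of $J_Y$, so $\Hom_S(I,A)$ embeds in $\Hom(J_Y,A)$. Lemma \ref{MCM} gives $h(C,Z)\leq16$ and $h(C,Z)\leq 15$ respectively. For $g=6$ the ideal $I$ has one further quadratic generator, so $\Hom_S(I,A)$ embeds in $\Hom(J_Y,A)\oplus A(2)$. Hence $h(C,Z)\leq10+1+5=16$.

For $g=10$ we apply the lemma to a general canonical curve $Y=C$, with ideal sheaf $\mathcal I$. Condition (a) is empty, and the cokernel in (b) is $H^1(\PR^9,\mathcal I^2(k))$. It vanishes for $k\leq1$, since then $H^0(\mathcal N^\vee(k))=0$. Wahl \cite{Wah} proved that for a general canonical curve it vanishes for all $k\geq3$. For $k=2$ it is the kernel of the Gaussian map
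\[\textstyle\Phi\colon\bigwedge^2H^0(K_C)\to H^0(K_C^3).\]
For a general curve of genus $10$ this map is surjective \cite{CHM}, and hence injective, as both sides have dimension $45$. The lemma therefore applies. Since $\omega$ is not a zero divisor on $\bigoplus_kH^0(\mathcal N(k))$, the sum defining $h(C,Z)$ telescopes, and
\[h(C,Z)\leq h^0(\mathcal N(-1))=h^1(\mathcal N^\vee(2)).\]
The bundle $\mathcal N^\vee(2)$ has rank $8$ and degree $90$, so its Euler characteristic is $18$. By (b) its sections come from the $28$ quadrics containing $C$. Thus $h(C,Z)\leq10=b(10)$.

\subsection{Brill--Noether generality}\label{BN}

It remains to show that, for $5\leq g\leq8$, the general curve in a non-hyperelliptic component $\cP$ satisfies the hypotheses of Proposition \ref{mukai}. The conditions on gonality also follow from \cite{Bud}, but we treat all the conditions together.

The zero of any differential of type $(2g-2)$ can be broken up into zeros of type $\mu$, and this preserves the parity when all the $m_i$ are even \cite{KZ}. By the classification of components, the closure of the image of $\cP$ in $\M_g$ therefore contains the image of the odd or the even component of $\cP(2g-2)$. So we may assume that $\mu=(2g-2)$. In genus $6$ these images have dimension $11$ and the bielliptic locus has dimension $10$, so we need only exclude the linear series listed in Proposition \ref{mukai}. Their absence is an open condition, so one example of each parity in each genus is enough.

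We start in genus $5$, with the two triples of quadrics
\begin{align}
(q_1,q_2,q_3)&=(x_0x_2-x_1^2+x_3^2,\ \ x_0x_3-x_1x_2,\ \ x_1x_3-x_2^2),\label{odd}\\
(q_1,q_2,q_3)&=(x_0x_2-x_1^2,\ \ x_0x_3-x_2^2,\ \ x_3^2).\label{even}
\end{align}
Each defines a subscheme of $\PR^3$ isomorphic to $\Spec\C[t]/(t^8)$ and supported at $p=(1:0:0:0)$. For instance, in \eqref{odd} put $x_0=1$ and $x_1=t$; the first two equations give $x_3=tx_2$ and $x_2=t^2(1-x_2^2)$, and the third becomes $t^2x_2^3=0$.

Let $C\subset\PR^4$ be defined by the quadrics $q_i+x_4l_i$, where the $l_i$ are general linear forms. It is smooth away from $x_4=0$ by Bertini's theorem, and smooth at $p$ because $l_3(p)\neq0$. So $C$ is a non-trigonal canonical curve of genus $5$ with $K_C\cong\OO_C(8p)$. The orders of $x_0,\ldots,x_4$ at $p$ are $0,1,2,3,8$ in case \eqref{odd} and $0,1,2,4,8$ in case \eqref{even}. Thus $h^0(4p)$ is $1$ and $2$ respectively, and genus $5$ is done.

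To raise the genus we attach elliptic tails, as in \cite{Bul}, and keep track of linear series by means of partitions, as in \cite{Pfl}. Say that a pointed curve $(C,p)$ of genus $g$ \emph{carries} a partition $\nu=(\nu_1\geq\cdots\geq\nu_r>0)$ if some line bundle $\mathcal L$ of degree $g-1$ satisfies
\[h^0\bigl(\mathcal L((i-\nu_i)p)\bigr)\geq i\qquad\text{for }1\leq i\leq r.\]
It then carries every partition contained in $\nu$. Carrying $(4,4)$ means having a $\grd{1}{g-3}$, and carrying $(3,3,3)$ means having a $\grd{2}{g-1}$. So for $g=6,7,8$ it suffices to find points of $\cP(2g-2)$ of both parities with the following property:
\begin{itemize}
\item[$(*)$] $(C,p)$ carries no partition of size greater than $g$ that is contained in $(4,4)$ or in $(3,3,3)$.
\end{itemize}

The curve of genus $5$ obtained from \eqref{odd} satisfies $(*)$. The partitions of size $6$ to be excluded are $(3,3)$, $(2,2,2)$, $(4,2)$ and $(3,2,1)$, and the first two would give a $\grd{1}{3}$. In the other two cases $\mathcal L$ and $K_C\otimes\mathcal L^{-1}$ are base point free pencils of degree $4$. Choose bases $u_0,u_1$ and $v_0,v_1$ of their sections. Then
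\[Q=(u_0v_0)(u_1v_1)-(u_0v_1)(u_1v_0)\]
is a non-zero quadric containing $C$.

For $(4,2)$ we may take $u_1$ vanishing to order at least $3$ at $p$, and then $Q\in(x_3,x_4)$. For $(3,2,1)$, Riemann--Roch lets us take both $u_1$ and $v_1$ vanishing to order at least $2$, and then $Q\in(x_4)+(x_2,x_3)^2$. But the three quadrics in \eqref{odd} are linearly independent modulo each of these two ideals. This proves $(*)$, and the next lemma supplies the induction.

\begin{lem}
Let $g\geq6$. If some $(C,q)\in\cP(2g-4)$ satisfies $(*)$, then $\cP(2g-2)$ has points of both parities satisfying $(*)$.
\end{lem}

\begin{proof}
Attach an elliptic curve $F$ to $C$ at $q$, and choose $p\in F$ so that $p-q$ has order $g-1$ or $2g-2$. Then $F$ has a differential with divisor $(2g-2)(p-q)$, and its residue at its only pole is zero. Together with the differential on $C$ it forms a twisted differential satisfying the global residue condition. By \cite{BCGGM}, the pointed curve $(C\cup F,p)$ is the limit of a one-parameter family in $\cP(2g-2)$.

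Parity is constant in families of spin curves \cite{Cor}, so the parity of this family is that of
\[h^0\bigl(C,(g-2)q\bigr)+h^0\bigl(F,(g-1)(p-q)\bigr).\]
The two choices for the order of $p-q$ give the two parities.

Suppose that the general member of the family carries a partition $\nu$ with $r$ rows that violates $(*)$. Fix a large integer $d$, and put $b_i=d-g+1+\nu_i-i$. Twisting $\mathcal L$ by a multiple of the marked point gives a $\grd{r-1}{d}$ whose vanishing orders there, in decreasing order, are at least $b_1>\cdots>b_r$. By \cite{EH}, we obtain a crude limit series on $C\cup F$ with the same property at $p$.

Let its $F$-aspect have vanishing orders $a_1>\cdots>a_r$ at $p$ and $c_1<\cdots<c_r$ at $q$. Let its $C$-aspect have vanishing orders $a_1'>\cdots>a_r'$ at $q$. Some non-zero section on $F$ vanishes on $a_ip+c_iq$, so
\[a_i'\geq d-c_i\geq a_i\geq b_i.\]
If $a_i'=b_i$, the line bundle of the $F$-aspect is $\OO_F(b_ip+(d-b_i)q)$. This happens for at most one $i$, because $0<|b_i-b_j|\leq4$ for $i\neq j$, while $p-q$ has order at least $5$. For every other $i$ we have
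\[a_i'\geq b_i+1=d-(g-1)+1+\nu_i-i.\]
Since the $a_i'$ are strictly decreasing, $(C,q)$ carries a partition obtained from $\nu$ by removing at most one box. Its size is greater than $g-1$, contradicting $(*)$ for $(C,q)$.
\end{proof}

This proves Proposition \ref{bound}, and with it Theorem \ref{main}.

\begin{rem}
The argument does not decide genus $9$. One always has
\[h(C,Z)\geq h^0(\mathcal N_C(-1))=b(g)+\dim\ker\Phi,\]
and the Gaussian map $\Phi$ is never injective when $g=9$ or $g\geq11$, so Proposition \ref{bound} fails in those genera. Each remaining non-hyperelliptic component in genus $10$ would be rational if its general curve satisfied $H^1(\mathcal I^2(k))=0$ for all $k$, but we have not proved this. We also do not know whether all the unlabelled strata in Theorem \ref{main} are rational.
\end{rem}

\end{document}
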